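\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\osc}{osc}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}_p}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}

\begin{document}

\title[$p$-Elasticae with self-contact]{Planar $p$-elasticae with self-contact and smooth unfolding of Jordan curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed wire lying in a plane may touch itself but cannot cross itself.
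We prove that, for every $p\in(1,\infty)$, the round circle is the only critical point of the $p$-bending energy under this constraint.
As an application, the constrained gradient flows take every Jordan curve of finite energy to a circle exponentially fast.
By a related argument we show that every smooth Jordan curve can be made convex by a smooth length-preserving motion that decreases no distance, as conjectured by Pardon.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since Euler, the equilibria of a thin wire have been modelled by critical points of the total squared curvature among curves of fixed length.
For $p\in(1,\infty)$, the same problem for the \emph{$p$-bending energy}
\[
\B[\gamma]:=\int_\gamma|k|^p\,ds
\]
leads to \emph{$p$-elasticae}.
Miura and Yoshizawa \cite{MY} determined all planar $p$-elasticae and deduced that the closed ones are the circle, a figure-eight, and their coverings.
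Stability \cite{MY2}, non-planar solutions \cite{GM,Gru} and gradient flows \cite{OPW,OW} have also been studied.

In these works the curve passes freely through itself.
A real wire does not, and the forces exchanged at contact points can hold it in shapes that solve no elastica equation.
Self-contact is central to the theory of knotted wires \cite{SvdM,GRvdM,Miu26,RvdM}, and in space it is observed to stabilize even unknotted ones \cite{Miu24}.
In the plane it occurs for rings under pressure or confinement \cite{FKR,DMN}.
This raises a basic question: can a closed planar wire, under no load at all, be locked by its own contacts?
Explicit formulae do not answer it, since the contact set may have infinitely many components, many layers may touch at one point, and the contact force is only a measure.

The aim of this paper is to show that a planar wire is never locked, in three senses: (i) it has no equilibrium other than the circle, (ii) its gradient flows always reach the circle, and (iii) a smooth Jordan curve can be opened smoothly without any two points approaching each other.
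We normalize the length to $2\pi$ and write $\T:=\R/2\pi\Z$.

\begin{definition}[$p$-Elastica with self-contact]\label{def:main}
Let $\A$ be the set of unit speed curves in $W^{2,p}(\T;\R^2)$ that are $C^1$-limits of counterclockwise $C^1$-embeddings.
An \emph{admissible path} from $\gamma\in\A$ is a $C^1$-map $[0,\ve_0)\ni\ve\mapsto\gamma_\ve\in W^{2,p}$ with values in $\A$ that starts at $\gamma$.
We call $\gamma$ a \emph{$p$-elastica with self-contact} if $\frac{d}{d\ve}\B[\gamma_\ve]\big|_{\ve=0}\geq0$ for every admissible path from $\gamma$.
\end{definition}

Our first result is the classification of these curves.
It assumes neither stability nor any structure of the contact set.

\begin{theorem}[Classification]\label{thm:class}
Let $p\in(1,\infty)$. A curve in $\A$ is a $p$-elastica with self-contact if and only if it is a round circle.
\end{theorem}

Next we consider dynamics.
Curve shortening flow keeps a Jordan curve embedded and makes it round \cite{GH,Gra}.
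Fourth order flows may instead create crossings \cite{Bla}, and for the elastic flow embeddedness is guaranteed only below a sharp energy threshold \cite{MMR}.
We therefore impose the non-crossing condition as a constraint.
Let $\cH$ be either $L^2(\T;\R^2)$, or $H^1(\T;\R^2)$ with squared norm $|\int\eta|^2+\int|\eta'|^2$.
Without the constraint, the first choice gives the fourth order flow of inextensible curves (see \cite{Koi} for $p=2$), and the second gives the second order flow of \cite{Wen,OPW}.

\begin{definition}[Weak solution]\label{def:flow}
A map $\gamma\in H^1_{\rm loc}([0,\infty);\cH)$ with $\gamma(t)\in\A$ for all $t$ is a \emph{weak solution of the non-crossing $p$-elastic flow} if the following hold.
\begin{itemize}
\item[(i)] For a.e.\ $t$ and every admissible path $\gamma_\ve$ from $\gamma(t)$, with initial velocity $\eta$, we have $(\partial_t\gamma,\eta)_{\cH}+\frac{d}{d\ve}\B[\gamma_\ve]\big|_{\ve=0}\geq0$.
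\item[(ii)] For $t_1=0$ and for a.e.\ $t_1>0$, and for all $t_2>t_1$, we have $\B[\gamma(t_2)]+\frac12\int_{t_1}^{t_2}\|\partial_t\gamma\|_\cH^2\leq\B[\gamma(t_1)]$.
\end{itemize}
\end{definition}

\begin{theorem}[Convergence to a circle]\label{thm:flow}
Let $p\in(1,\infty)$ and $\gamma_0\in\A$.
Then a weak solution with $\gamma(0)=\gamma_0$ exists.
For every such solution there is a unit circle $\gamma_\infty$ with
\[
\|\gamma(t)-\gamma_\infty\|_{W^{2,p}}\leq Ce^{-ct}\qquad(t\geq0),
\]
where $C,c>0$ depend only on $p$ and an upper bound for $\B[\gamma_0]$.
In particular, all contacts disappear after a time depending only on these quantities.
\end{theorem}

\begin{remark}
We do not claim uniqueness of weak solutions.
The rate comes from a global gradient inequality (Proposition \ref{prop:PL}), whose constant is obtained by compactness.
\end{remark}

Our last result is independent of $p$.
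The carpenter's rule theorem of Connelly--Demaine--Rote \cite{CDR} (see also \cite{Str}) says that a simple polygon can be made convex by a motion that preserves edge lengths and decreases no distance.
Pardon \cite{Par} extended it to rectifiable Jordan curves by polygonal approximation.
That limit does not control the derivatives of the curvature, and among the open problems closing \cite{Par} he conjectured that a smooth curve can be kept smooth.
We prove this, with smoothness in both variables up to the final time.

\begin{theorem}[Smooth unfolding]\label{thm:unfold}
Let $\gamma_0:\T\to\R^2$ be a $C^\infty$ unit speed Jordan curve.
Then there is a $C^\infty$-map $[0,1]\times\T\ni(t,s)\mapsto\gamma_t(s)$, starting at $\gamma_0$, such that
\begin{itemize}
\item[(i)] each $\gamma_t$ is a unit speed Jordan curve, and $\gamma_1$ is convex;
\item[(ii)] $t\mapsto|\gamma_t(s)-\gamma_t(s')|$ is nondecreasing for all $s,s'$;
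\item[(iii)] for each $s$, the curvature $k_t(s)$ moves monotonically towards $0$ without changing sign.
\end{itemize}
\end{theorem}

By (iii), this single motion makes all the energies $\B$ nonincreasing at once.
To our knowledge the three theorems are new, the first two even for $p=2$.

We end the introduction with an outline of the proofs.
Their common source is the argument of \cite{CDR}, in which a stress obstructing the motion is lifted to a function on the plane (the Maxwell--Cremona lifting) and then excluded by looking at the maximum of that function.
Stresses given by measures appear in \cite{Par}, self-touching linkages in \cite{CDR2,ADG}, and expansive mechanisms with rigid convex parts in \cite{Str,RSS}.

In Section \ref{sec:EL} we derive the Euler--Lagrange equation.
The contact forces inside and outside the curve each have a convex lifting, and the bending moment $p|k|^{p-2}k$ is the \emph{jump} between the two.
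Since the moment has the sign of the curvature, a maximum principle survives the jump.
This proves Theorem \ref{thm:class} in Section \ref{sec:class}, and Theorem \ref{thm:flow} follows in Section \ref{sec:flow}.
In Section \ref{sec:unfold} we cut a smooth curve into rigid arcs along level sets of its tangential angle, and obtain smooth motions that bring it close to a convex curve.
Such motions degenerate at convexity, so a separate construction is needed to remove the last dents in finite time.

\section{The Euler--Lagrange equation}\label{sec:EL}

For a unit speed curve we write $T=\gamma'=(\cos\theta,\sin\theta)$, $N=JT$ and $k=\theta'$, where $J$ is the rotation by $\pi/2$.
We set $m:=p|k|^{p-2}k$.
The left side of the curve is called side $+$ and the right side is called side $-$.
For a counterclockwise embedding these are the inside and the outside.

\subsection{Contact pairs}

Let $\gamma\in\A$ and $x\in\gamma(\T)$.
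The set $\gamma^{-1}(x)$ is finite, and the tangents there are parallel, since a transversal crossing would persist under $C^1$-perturbations.
Hence, in a small square centered at $x$, the curve consists of graphs of small slope over the tangent line, one for each point of $\gamma^{-1}(x)$.
We call them \emph{strands}.
Every curve $C^1$-close to $\gamma$ has corresponding strands.
For an embedding they are strictly ordered and the gaps between them lie alternately inside and outside, so that neighbouring strands have opposite directions.

\begin{lemma}\label{lem:order}
The order of the strands is the same for all embeddings sufficiently $C^1$-close to $\gamma$.
\end{lemma}

\begin{proof}
Consider two strands $s\neq s'$ through $x$, with $T(s')=\pm T(s)$.
Let $[0,r_0]$ be the maximal interval on which $\gamma(s+r)=\gamma(s'\pm r)$.
It is bounded.
Otherwise $\gamma$ would be a multiple covering (sign $+$), although its rotation number is one, or $\gamma'$ would vanish somewhere (sign $-$).
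For a nearby embedding, the side on which the second strand lies relative to the first is constant along this interval.
Near $\gamma(s+r_0)$ the two strands of $\gamma$ are different graphs, so there the side is determined by $\gamma$.
\end{proof}

For $\sigma=\pm$, let $C^\sigma$ be the set of pairs $(s,s')$ such that $\gamma(s)=\gamma(s')$ and the strand $s'$ is the immediate neighbour of the strand $s$ on its side $\sigma$.
This set is symmetric, each $s$ has at most one partner, and $T(s')=-T(s)$ on it.
Moreover,
\begin{equation}\label{eq:usc}
\text{if $\gamma_j\to\gamma$ in $C^1$ within $\A$, then limits of pairs in $C^\sigma[\gamma_j]$ lie in $C^\sigma[\gamma]$.}
\end{equation}
Indeed, such pairs stay away from the diagonal, and the strands of $\gamma_j$ inherit the order of those of $\gamma$.
An intermediate strand would therefore be squeezed through the contact point of $\gamma_j$.
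In particular $C^\sigma$ is compact.

We call $(\sigma,s)$ \emph{free} if $s$ has no partner in $C^\sigma$.
A \emph{ray from $(\sigma,s)$} is a ray from $\gamma(s)$ whose direction $e$ satisfies $\sigma e\cdot N(s)>0$.
A free $(\sigma,s)$ is \emph{exposed} if some ray from it does not meet the curve again.
For nearby embeddings such a ray lies in the unbounded side, so $\sigma=-$ in this case.
The outermost strand at a point of a supporting line is exposed.

\begin{lemma}\label{lem:unlink}
In each of the following cases, no pair in $C^\sigma$ has exactly one of its points in the open arc from $s$ to $s'$.
\begin{itemize}
\item[(a)] $(s,s')\in C^\sigma$.
\item[(b)] $(\sigma,s)$ is free, a ray from it first meets the curve again transversally, and $s'$ is the extreme strand there facing the ray. In this case $(\sigma,s')$ is free.
\item[(c)] $(\sigma,s)$ and $(\sigma,s')$ are exposed.
\end{itemize}
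\end{lemma}

\begin{proof}
Fix a pair in $C^\sigma$ other than $\{s,s'\}$, and take an embedding very close to $\gamma$.
The pair determines a short crosscut of side $\sigma$, across the gap between its two strands.
Parameters close to $s$ and $s'$ are joined within side $\sigma$ by a path: a short crosscut in (a), a segment parallel to the ray in (b), and two rays together with a large circular arc in (c).
In (b) the segment arrives on side $\sigma$ of the extreme strand, so $(\sigma,s')$ is free.
The path misses the first crosscut, because they are either far apart or lie in different gaps.
Since a crosscut separates side $\sigma$, the endpoints of the two do not alternate on $\T$.
\end{proof}

\subsection{Variations}

A \emph{variation} of $\gamma$ is a field $\eta\in W^{2,p}(\T;\R^2)$ with $\eta'=\psi N$, where $\psi\in W^{1,p}(\T)$.
We put $\delta\B(\eta):=\int m\psi'$.
Any $\psi\in W^{1,p}(\T)$ and $e\in\R^2$ give a variation
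\begin{equation}\label{eq:transport}
\eta_\gamma[\psi,e](s):=e+\int_0^s(\psi-c\cdot N)N,\qquad c:=\Big(\int N\otimes N\Big)^{-1}\int\psi N.
\end{equation}
A variation is \emph{opening} if
\begin{equation}\label{eq:open}
\sigma\big((\eta\cdot N)(s)+(\eta\cdot N)(s')\big)<0\qquad\text{for all }(s,s')\in C^\sigma,\ \sigma=\pm.
\end{equation}
By \eqref{eq:usc}, this property is stable under $C^1$-perturbations of $\gamma$ in $\A$ and uniform perturbations of $\eta$.

\begin{lemma}\label{lem:var}
Every $\gamma\in\A$ has an opening variation.
Every opening variation is the initial velocity of an admissible path.
Conversely, the initial velocity of an admissible path satisfies \eqref{eq:open} with $\leq$ in place of $<$.
\end{lemma}

\begin{proof}
Take cutoff functions $\chi_R\geq0$, supported in finitely many of the above squares $R$, whose sum is positive on the curve.
In $R$, number the strands in increasing order along the vertical unit vector $e_R$, and put $\xi_R:=i\chi_R(\gamma)e_R$ on the $i$-th strand.
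Then $\xi:=\sum_R\xi_R$ satisfies \eqref{eq:open}.
So does $\eta:=\xi-c\gamma-\zeta T$, where $c$ is the mean of $\xi'\cdot T$ and $\zeta'=\xi'\cdot T-c$.
We have $\eta'=\psi N$ with $\psi\in L^p$.
Approximating $\psi$ by smooth functions in \eqref{eq:transport} gives an opening variation.

Along a $C^1$-path with initial velocity $\eta$, the height of the strand $s'$ over the strand $s$, measured in the direction $\sigma N(s)$, changes by
\[
-\sigma\ve\big((\eta\cdot N)(s)+(\eta\cdot N)(s')+o(1)\big).
\]
Here $o(1)\to0$ as $\ve\to0$ and the abscissa tends to that of the contact point.
With Lemma \ref{lem:order} this gives the last assertion.
Finally, let $\eta$ be opening.
By the implicit function theorem, the angles $\theta+\ve\psi+c(\ve)\cdot N$ define closed curves for some smooth $c(\ve)=O(\ve^2)$.
After suitable translations their initial velocity is $\eta$.
The heights above are nonnegative at $\ve=0$, so these curves are embedded for small $\ve>0$.
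\end{proof}

Let $H^{-1}$ be the dual of $H^1(\T;\R^2)$.
We say that $\gamma$ is \emph{in equilibrium with the load} $f\in H^{-1}$ if
\begin{equation}\label{eq:load}
\delta\B(\eta)+\langle f,\eta\rangle\geq0\qquad\text{for all opening variations $\eta$.}
\end{equation}
By Lemma \ref{lem:var} it is equivalent to require this for all initial velocities of admissible paths, since adding a small opening variation makes such a velocity opening.
Thus Definition \ref{def:main} is the case $f=0$.

\begin{proposition}\label{prop:EL}
Let $\gamma$ be a $p$-elastica with self-contact.
For $\sigma=\pm$ there are a finite measure $\nu^\sigma\geq0$ on $\T$, which is the sum of the two marginals of a nonnegative measure on $C^\sigma$, and affine functions
\[
\ell^\sigma_s(x)=\ell^\sigma_0(x)+\int_{(0,s]}(x-\gamma(r))\cdot T(r)\,d\nu^\sigma(r),\qquad \ell^-_0=0,
\]
which are $2\pi$-periodic in $s$, such that the Lipschitz functions $\vp^\sigma(s):=\ell^\sigma_s(\gamma(s))$ satisfy
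\begin{equation}\label{eq:jump}
m=\vp^--\vp^+.
\end{equation}
In particular, $k$ is continuous.
\end{proposition}

\begin{proof}
Send a variation $\eta$ to the element of $\R\times C(C^+\sqcup C^-)$ formed by $\delta\B(\eta)$ and the left-hand side of \eqref{eq:open}.
The image is a linear space that misses the open cone of strictly negative elements.
The Hahn--Banach theorem gives $\kappa\geq0$ and measures $\nu^\pm$ as in the statement, not all zero, with
\[
\kappa\int m\psi'=\int\eta\cdot N\,d(\nu^--\nu^+).
\]
An opening variation shows that $\kappa>0$, so we may take $\kappa=1$.

The integrand defining $\ell_s^\sigma$ takes opposite values at the two points of a contact pair.
Hence $\ell_s^\sigma$ is periodic.
We have $(\vp^\sigma)'=\nabla\ell^\sigma_s\cdot T$ and $d(\nabla\ell_s^\sigma)=T\,d\nu^\sigma$, so
\[
\int\eta\cdot N\,d\nu^\sigma=-\int\psi N\cdot J\nabla\ell_s^\sigma=\int\vp^\sigma\psi'.
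\]
Thus $\int(m-\vp^-+\vp^+)\psi'=0$ whenever $\int\psi N=0$.
It follows that $m-\vp^-+\vp^+$ is an affine function of $\gamma$, which we absorb into $\ell_0^+$.
\end{proof}

\section{Classification}\label{sec:class}

\begin{proof}[Proof of Theorem \ref{thm:class}]
The circle minimizes $\B$ by Jensen's inequality.
Conversely, let $\gamma$ be a $p$-elastica with self-contact.
Shift the parameter so that $(-,0)$ is exposed, and apply Proposition \ref{prop:EL}.
In each case of Lemma \ref{lem:unlink}, the integral of $(x-\gamma)\cdot T\,d\nu^\sigma$ over the open arc vanishes.
Hence
\begin{equation}\label{eq:same}
\ell^\sigma_s=\ell^\sigma_{s'}\qquad\text{in cases (a)--(c), provided that $\nu^\sigma(\{s\})=0$.}
\end{equation}
Here we used that partners carry equal atoms and that free points carry none.

\textbf{Step 1} (\textsl{Maximum principle})\textbf{.}
We claim that $\vp^\pm\leq0$.
For $\delta>0$ put
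\[
\Phi^\sigma(s):=\vp^\sigma(s)+\delta|\gamma(s)|^2,\qquad P^\sigma(s):=\nabla\ell_s^\sigma+2\delta\gamma(s).
\]
In the sense of measures,
\[
(\Phi^\sigma)''=\nu^\sigma+(2\delta+kP^\sigma\cdot N)\,ds.
\]
Let $(\sigma,s)$ maximize $\Phi^\sigma(s)$ over both variables.
Then $\nu^\sigma$ has no atom at $s$, so $P^\sigma$ is continuous at $s$ and $2\delta+kP^\sigma\cdot N\leq0$ there.
Also $\vp^\sigma(s)\geq\vp^{-\sigma}(s)$, so \eqref{eq:jump} gives $\sigma k(s)\leq0$.
Therefore
\begin{equation}\label{eq:hopf}
\sigma P^\sigma(s)\cdot N(s)>0\qquad\text{at every maximum point $(\sigma,s)$.}
\end{equation}

If $s$ had a partner $s'$ in $C^\sigma$, then by \eqref{eq:same} the point $(\sigma,s')$ would also be a maximum point, with the same $P^\sigma$ and the opposite normal.
This contradicts \eqref{eq:hopf}, so $(\sigma,s)$ is free.
By Sard's theorem there is a ray from $(\sigma,s)$ that is transversal to the curve and whose direction $e$ is so close to $\sigma N(s)$ that $P^\sigma(s)\cdot e>0$.
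The function $\ell_s^\sigma(x)+\delta|x|^2$ increases strictly along this ray.
If the ray met the curve again, case (b) of \eqref{eq:same} would give $\Phi^\sigma(s')>\Phi^\sigma(s)$.
Hence $(\sigma,s)$ is exposed, and case (c) gives $\ell^\sigma_s=\ell^-_0=0$.
Thus $\vp^\pm\leq\delta\max|\gamma|^2$, and we let $\delta\to0$.

\textbf{Step 2} (\textsl{Convexity})\textbf{.}
The support of $\nu^-$ does not contain $0$.
If it were nonempty, with first point $s_1>0$, then
\[
\vp^-(s)=\int_{[s_1,s]}(\gamma(s)-\gamma(r))\cdot T(r)\,d\nu^-(r)>0
\]
for $s$ slightly larger than $s_1$, contrary to Step 1.
Hence $\vp^-=0$ and $m=-\vp^+\geq0$.
A closed curve with $k\geq0$ and rotation number one is a convex Jordan curve, so $\nu^+=0$ as well.

Now $m'=c\cdot T$ for a constant vector $c$, and hence $\lambda:=c\cdot N+(p-1)|k|^p$ is constant.
This gives
\[
(mN)'+\big((2p-1)|k|^p-\lambda\big)T=Jc,
\]
which is the integrated Euler--Lagrange equation of $\B+\lambda\,\mathrm{Length}$.
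Thus $\gamma$ is a closed $p$-elastica.
By \cite[Theorem 5.6]{MY} it is a covering of a circle or of a figure-eight.
Being embedded, it is a circle.
\end{proof}

\section{Gradient flows}\label{sec:flow}

\begin{lemma}\label{lem:PS}
Let $\gamma_j\in\A$ have bounded energy and be in equilibrium with loads $f_j$ bounded in $H^{-1}$.
If $\gamma_j\to\gamma$ in $C^1$, then $\gamma_j\to\gamma$ in $W^{2,p}$.
If also $f_j\to0$, then $\gamma$ is a circle.
\end{lemma}

\begin{proof}
Clearly $\gamma\in\A$, and we may assume that $\theta_j\to\theta$ uniformly.
Let $\eta_0'=\psi_0N$ with $\eta_0$ opening for $\gamma$ and $\eta_0(0)=0$, and let $\delta>0$.
The variations $\eta_{\gamma_j}[\theta-\theta_j+\delta\psi_0,0]$ converge to $\delta\eta_0$ in $C^1$, and the corresponding vectors $c$ in \eqref{eq:transport} tend to zero.
They are opening for large $j$, so \eqref{eq:load} and convexity give
\[
\B[\gamma_j]-\B[\gamma]\leq\int m_j(k_j-k)\leq C\delta+o(1).
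\]
Hence $k_j\to k$ in $L^p$.
If $f_j\to0$, we transport any opening variation of $\gamma$ to $\gamma_j$ by \eqref{eq:transport} and pass to the limit in \eqref{eq:load}.
Then Theorem \ref{thm:class} applies.
\end{proof}

\begin{proposition}[Global gradient inequality]\label{prop:PL}
For every $M$ there is $C=C(p,M)$ such that, if $\gamma\in\A$ is in equilibrium with $f$ and $\B[\gamma]\leq M$, then
\[
\B[\gamma]-2\pi\leq C\|f\|_{H^{-1}}^2.
\]
\end{proposition}

\begin{proof}
Otherwise $\B[\gamma_j]-2\pi>j\|f_j\|_{H^{-1}}^2$ along a sequence, and so $f_j\to0$.
After translations, a subsequence converges to a circle in $W^{2,p}$ by Lemma \ref{lem:PS}.
For large $j$ there is no contact, and \eqref{eq:load} is an equality for all variations.
Inserting \eqref{eq:transport} gives $|\int m_j\psi'|\leq C\|\psi\|_{L^2}$ for all $\psi$.
Thus $m_j$ is bounded in $H^1$, and $k_j\to1$ uniformly.

Drop the index and write $\theta=s+u+\mathrm{const}$ with $\int u=0$.
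Since $\int e^{i\theta}(e^{-iu}-1)=0$, we have $|\int uN|\leq C\|u'\|_{L^2}^2$.
Testing with $\eta_\gamma[u,0]$ and using $\int p\psi'=0$, we get
\[
c\|u'\|_{L^2}^2-C\|u'\|_{L^2}^3\leq\int(m-p)(u-c_u\cdot N)'\leq C\|f\|_{H^{-1}}\|u'\|_{L^2},
\]
where $c_u$ is the vector in \eqref{eq:transport}.
Hence $\B[\gamma]-2\pi\leq C\|u'\|_{L^2}^2\leq C\|f\|_{H^{-1}}^2$ for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
\textbf{Step 1} (\textsl{Existence})\textbf{.}
For $\tau>0$, let $\gamma_n$ minimize $\B[\gamma]+\frac1{2\tau}\|\gamma-\gamma_{n-1}\|_\cH^2$ over $\A$.
A minimizer exists because $\A$ is weakly sequentially closed.
With $v_n:=(\gamma_n-\gamma_{n-1})/\tau$, the curve $\gamma_n$ is in equilibrium with $(v_n,\cdot)_\cH$, and
\[
\B[\gamma_n]+\tfrac\tau2\|v_n\|_\cH^2\leq\B[\gamma_{n-1}].
\]
Let $\gamma^\tau$ and $v^\tau$ be the piecewise constant interpolations.
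Along a sequence $\tau\to0$ we have $v^\tau\rightharpoonup\partial_t\gamma$ in $L^2(0,\infty;\cH)$, and $\gamma^\tau(t)\to\gamma(t)$ in $\cH$ locally uniformly in $t$.
By the energy bound the latter convergence also holds in $C^1$, and $t\mapsto\gamma(t)$ is continuous in $C^1$.

By Lemma \ref{lem:PS}, for each $t$ and $M$ we have
\[
\|\gamma^\tau(t)-\gamma(t)\|_{W^{2,p}}\mathbf 1_{\{\|v^\tau(t)\|_\cH\leq M\}}\to0.
\]
By Chebyshev's inequality, $\gamma^\tau\to\gamma$ in $W^{2,p}$ locally in measure, and hence for a.e.\ $t$ along a subsequence.
This gives (ii) of Definition \ref{def:flow}.

Fix $(\psi,e)$ in a countable dense subset of $W^{1,p}\times\R^2$.
The set of times at which $\eta_{\gamma(t)}[\psi,e]$ is opening is open.
On its compact subsets, $\eta_{\gamma^\tau(t)}[\psi,e]$ is opening for small $\tau$.
We multiply \eqref{eq:load} by a nonnegative test function in $t$ supported in this set and pass to the limit.
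By density, $\gamma(t)$ is in equilibrium with $(\partial_t\gamma,\cdot)_\cH$ for a.e.\ $t$, which is (i).

\textbf{Step 2} (\textsl{Convergence})\textbf{.}
For any weak solution put $E(t):=\B[\gamma(t)]-2\pi$ and $I(t):=\int_t^\infty\|\partial_t\gamma\|_\cH^2$.
By (ii) and Proposition \ref{prop:PL}, $I\leq2E\leq-CI'$ a.e.
Thus $I$ decays exponentially, and so does $E(t+1)\leq\int_t^{t+1}E\leq CI(t)$.
Since $\int_t^\infty\|\partial_t\gamma\|_\cH\leq\sum_{n\geq0}I(t+n)^{1/2}$, the curve converges exponentially in $\cH$, and by interpolation in $C^1$.
Finally, $E=\int(|k|^p-1-p(k-1))$ yields $\|k-1\|_{L^p}\leq C(E^{1/2}+E^{1/p})$.
As $\gamma''=kJ\gamma'$, the proof is complete.
\end{proof}

\section{Smooth unfolding}\label{sec:unfold}

All closed curves in this section are counterclockwise unit speed Jordan curves.
We say that $\gamma$ \emph{unfolds} to $\tilde\gamma$ if they are joined by a smooth motion satisfying (ii) and (iii) of Theorem \ref{thm:unfold}.
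This relation is transitive, since time can be reparametrized to be flat at the junctions.

Fix a smooth reference curve $\bar\gamma$.
Let $\K(\bar\gamma)$ consist of the $C^{1,1}$-curves, modulo rigid motions, whose curvature lies between $0$ and $\bar k$ a.e.\ and which satisfy $|\gamma(s)-\gamma(s')|\geq|\bar\gamma(s)-\bar\gamma(s')|$ for all $s,s'$.
This set is compact under uniform convergence of $\theta$, which implies weak$^*$ convergence of $k$.
In particular $\cN[\gamma]:=\int k_-$ is continuous on it.
There is $\Lambda\geq1$ with $\operatorname{dist}_\T(s,s')\leq\Lambda|\gamma(s)-\gamma(s')|$ throughout $\K(\bar\gamma)$.
We fix $\omega>0$ small, with $2\Lambda\tan\omega<1$.

\subsection{Infinitesimal motions}

For an arc $[s,s']$ and a signed measure $\mu$, define
\begin{gather*}
A_{s,s'}(x):=(x-\gamma(s))\times(\gamma(s')-\gamma(s)),\\
Q[\mu](s,s'):=\int_{[s,s']}A_{s,s'}(\gamma)\,d\mu,\qquad M[\mu]:=\int_\T(1,\gamma)\,d\mu\in\R^3.
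\end{gather*}
We identify functions with measures through $ds$.
Suppose that the curvature changes at the rate $\dot k=-\mu$.
In the frame attached at $s$, the point $\gamma(s')$ has velocity $-\int_s^{s'}J(\gamma(s')-\gamma)\,d\mu$.
Hence
\[
\tfrac{d}{dt}\tfrac12|\gamma(s')-\gamma(s)|^2=Q[\mu](s,s'),
\]
and the curve stays closed if $M[\mu]=0$.
In that case the two arcs joining a pair give the same value of $Q$.
If $\mu=g'$ on the arc, then differentiating $|\int T|^2=\iint\cos(\theta(u)-\theta(v))$ gives
\begin{equation}\label{eq:double}
Q[g'](s,s')=\frac12\iint_{[s,s']^2}\sin(\theta(u)-\theta(v))\,(g(u)-g(v))\,du\,dv.
\end{equation}
Thus $Q[g']\geq0$ if $\osc\theta<\pi$ on the arc and $\theta$ and $g$ are nondecreasing functions of a common quantity.
On such an arc $Q[k]>0$ unless the arc is straight.

Let $\gamma\in\K(\bar\gamma)$.
A value in $\R/2\pi\Z$ is \emph{regular} if it lies outside $\theta(\{\bar k=0\})$ and is not the direction of a nontrivial straight arc.
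Almost every value is regular, since $\theta$ is Lipschitz and $\theta'=0$ a.e.\ on $\{\bar k=0\}$.
Preimages of regular values are called \emph{regular points}.
At such a point $\theta$ is locally monotone and strictly crosses its value, in the direction given by the sign of $\bar k$.
In particular, a regular value has finitely many preimages.

Given finitely many regular points $s_i$, take $\delta>0$ so small that every straight arc, possibly a point, that meets some $[s_i-\delta,s_i+\delta]$ lies in $\{\bar k\neq0\}$.
An arc is \emph{tame} if $\osc\theta<1$ on it and it either misses all these intervals or lies in $\{\bar k\neq0\}$.
Tameness is an open condition, and straight arcs are tame.
A \emph{bump} at $s_i$ is a smooth $\beta_i\geq0$ supported in $[s_i-\delta,s_i+\delta]$ with $\int\beta_i|k|=1$.
We use rates of the form
\begin{equation}\label{eq:rho}
\rho=c+\sum_i\mu_i\beta_i,\qquad c,\mu_i>0.
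\end{equation}
On a tame arc, either $\rho$ is constant or $\bar k$ has one sign.
By \eqref{eq:double},
\begin{equation}\label{eq:tame}
Q[\rho\tilde k]\geq0\quad\text{on the tame arcs of $\gamma$,}
\end{equation}
where $Q$ is computed for any curve with $|\tilde\theta-\theta|<1$ and with $\tilde k$ between $0$ and $\bar k$.

\subsection{Hinges}

\begin{definition}\label{def:hinge}
A \emph{hinge system} is a finite set of regular points $s_i$, with signs $\sigma_i:=\operatorname{sign}\bar k(s_i)$ not all positive, cutting $\gamma$ into \emph{pieces} such that
\begin{itemize}
\item[(H1)] $\osc\theta\leq\omega$ on each piece;
\item[(H2)] the two pieces adjacent to $s_i$ lie, apart from $\gamma(s_i)$, strictly on side $\sigma_i$ of the tangent line at $s_i$.
\end{itemize}
\end{definition}

Every non-convex $\gamma\in\K(\bar\gamma)$ has a hinge system.
Indeed, take the preimage of a fine finite set of regular values, one of which is crossed downwards.
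In the interior of each piece, $\theta$ stays strictly between two consecutive values, and this gives (H2).

Let $K_i$ be the convex hull of the $i$-th piece.
These hulls meet only at the common endpoints of consecutive pieces.
To see this, note that by (H1) each point of $K_i$ is within $2\tan\omega\cdot d(r)$ of some $\gamma(r)$ on the piece, where $d(r)$ is the distance from $r$ to the nearest hinge.
For $r,r'$ in different pieces we have $d(r)+d(r')\leq\Lambda|\gamma(r)-\gamma(r')|$, and $2\Lambda\tan\omega<1$.

\begin{lemma}\label{lem:hinge}
Let $\Sigma$ be a compact set of pairs, none of which lies in a single closed piece.
Then there is $\mu=\sum\sigma_i\mu_i\delta_{s_i}$ with all $\mu_i>0$, $M[\mu]=0$, and $Q[\mu]>0$ on $\Sigma$.
\end{lemma}

\begin{proof}
Suppose not.
On the space $\{M[\mu]=0\}$, zero then lies in the convex hull of the compact family of functionals $\mu_i$ and $Q[\mu](s,s')$, $(s,s')\in\Sigma$.
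So there are finitely many arcs $I_j$ with endpoints in $\Sigma$, weights $w_j>0$ and $\xi_i\geq0$, and an affine function $\ell$, such that
\begin{equation}\label{eq:dual}
\sum_{j:\,s_i\in I_j}w_jA_j(\gamma(s_i))+\ell(\gamma(s_i))=-\sigma_i\xi_i\qquad\text{for all }i.
\end{equation}
Here $A_j$ is the affine function of the arc $I_j$, and either some arc is present or some $\xi_i$ is positive.

Let $n_j(x)$ be the winding number of the loop formed by $\gamma|_{I_j}$ and its chord.
It is bounded, as the loop has finite total curvature.
Let $D$ be the inside of $\gamma$, and put
\[
\vp:=\sum_jw_jn_jA_j+\ell\,\mathbf 1_D.
\]
Off the curve, $n_jA_j$ is locally affine, except along the chord, where it is locally an affine function plus $\max\{A_j,0\}$.
Thus $\vp$ is compactly supported and locally convex off the curve, with bounded gradient.
It has continuous extensions $\vp^\pm$ from the two sides.
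By \eqref{eq:dual},
\begin{equation}\label{eq:jump2}
\vp^{-\sigma_i}-\vp^{\sigma_i}=\xi_i\geq0\qquad\text{at }\gamma(s_i).
\end{equation}

The $K_i$ form a closed chain of convex bodies.
Its complement $\Omega$ therefore has two components, $\Omega^+\subset D$ and the unbounded one $\Omega^-$, and each hinge is on the boundary of both.
For $\delta>0$, maximize $\vp^\sigma+\delta|x|^2$ over $\sigma=\pm$ and over $x$ in the intersection of $\overline{\Omega^\sigma}$ with a large closed disc.
By strict convexity, a maximum point cannot be the midpoint of a limit of segments in $\Omega^\sigma$ within the disc.
This excludes the interior points of $\Omega^\sigma$.
Using a supporting line, it also excludes the points of $\partial K_i$ other than hinges.
At a hinge, \eqref{eq:jump2} allows us to take $\sigma=-\sigma_i$, and by (H2) the tangent line provides such a segment.
Hence the maximum is on the large circle.
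Letting $\delta\to0$, we obtain $\vp\leq0$ in $\Omega$.

A nonpositive locally convex function on a domain vanishes identically if it vanishes at one point.
So $\vp=0$ in $\Omega^-$.
At a negative hinge, \eqref{eq:jump2} then gives $\vp^+\geq0$.
By convexity along the tangent line, $\vp$ vanishes at nearby points of that line, which belong to $\Omega^+$.
Thus $\vp=0$ in $\Omega^+$ too.

Consequently all $\xi_i=0$, and no chord meets $\Omega$, since it would produce a crease.
By (H2) a segment cannot pass from one hull to the next through a hinge.
So each chord lies in one $K_i$, and its endpoints lie in one piece.
This is a contradiction.
\end{proof}

\begin{proposition}\label{prop:rate}
Let $\gamma\in\K(\bar\gamma)$ have a hinge system.
Then there is a rate \eqref{eq:rho} such that $M[\rho k]=0$, the vectors $M[\beta_ik]$, $i=1,2,3$, are independent, and $Q[\rho k]>0$ on the compact set of pairs not joined by a tame arc.
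The ratio $c/\int\rho|k|$ and the supports of the bumps can be taken arbitrarily small.
\end{proposition}

\begin{proof}
Enlarge each piece to a slightly longer open arc.
By (H1) and (H2), every subarc $[s,s']$ of an enlarged piece satisfies $\sigma_iA_{s,s'}(\gamma(s_i))\geq0$ at each hinge that it contains.
Apply Lemma \ref{lem:hinge} to the set $\Sigma$ of all other pairs.

Three consecutive hinges are not collinear, by (H2).
So we may add $ck$ to $\mu$ and restore $M=0$ by changing three weights by $O(c)$.
For small $c>0$ we still have $Q>0$ on $\Sigma$.
On subarcs of enlarged pieces, $Q\geq cQ[k]$.
Hence $Q>0$ for every pair not joined by a straight arc.
Finally, replace $\sigma_i\delta_{s_i}$ by $\beta_ik$ with narrow bumps and adjust the three weights again.
This changes $Q$ by a uniformly small amount.
\end{proof}

\begin{lemma}[Leaving a compact set]\label{lem:leave}
Let $\mathcal C\subset\K(\bar\gamma)$ be a compact set of non-convex curves.
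Every smooth curve in $\mathcal C$ unfolds to a curve outside $\mathcal C$, its curvature being multiplied by a positive function.
If every curve in $\mathcal C$ has a hinge system disjoint from a given closed arc $I$, this function can be taken larger than $\frac12$ on $I$.
\end{lemma}

\begin{proof}
Take $\gamma_*\in\mathcal C$ and its rate $\rho$ from Proposition \ref{prop:rate}.
For a smooth curve in $\K(\bar\gamma)$ near $\gamma_*$, consider
\begin{equation}\label{eq:motion}
k_t=k\exp\Big(-t\rho-\sum_{i=1}^3u_i(t)\beta_i\Big),\qquad u_i(0)=0.
\end{equation}
The condition $M[\dot k_t]=0$ is a smooth ODE for $u\in\R^3$, and $\dot u$ is small as long as $\theta_t$ is near $\theta_*$.
Then $Q[-\dot k_t]\geq0$ by \eqref{eq:tame} on tame arcs, and by continuity for the remaining pairs.
So there are a neighbourhood of $\gamma_*$ and a time $t_*>0$ for which \eqref{eq:motion} is an unfolding on $[0,t_*]$.
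It decreases $\int|k|$ by at least $2\pi ct_*$.

Cover $\mathcal C$ by finitely many such neighbourhoods and repeat.
After finitely many steps the curve has left $\mathcal C$.
In the second situation, arrange that the bumps vanish on $I$ and that $c\leq\ve\,|\frac{d}{dt}\int|k_t||$ in every step.
The total factor on $I$ is then at least $\exp(-\ve\int|\bar k|)$.
\end{proof}

\begin{lemma}[Inserting segments]\label{lem:insert}
Let $\gamma$ be smooth and non-convex, and let $Y\subset\R/2\pi\Z$ be a compact null set.
Then $\gamma$ unfolds to curves, arbitrarily $C^1$-close to it, whose curvature vanishes near $\theta^{-1}(Y)$.
\end{lemma}

\begin{proof}
Take $\bar\gamma=\gamma_*=\gamma$ in the previous proof.
Multiply \eqref{eq:motion} by $1-t\chi(\theta)/t_0$ for $t\in[0,t_0]$, where $\theta$ is the initial angle and the smooth function $0\leq\chi\leq1$ equals $1$ near $Y$.
We first choose $t_0$ small, and then choose $\chi$ so that $t_0^{-1}\int\chi(\theta)|k|$ is small.
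This is possible because $\int_{\theta^{-1}(Y)}|k|=0$ by the area formula.

The new term in $\dot k_t$ is small in $L^1$.
So the ODE for $u$ is still solvable with $\dot u$ small, and $Q>0$ persists for pairs not joined by a tame arc.
On a tame arc that misses the bumps, $\theta_t$ and a primitive of $-\dot k_t$ are nondecreasing functions of $\theta$.
On the other tame arcs they are monotone in the same direction.
Hence \eqref{eq:double} applies in both cases.
\end{proof}

\subsection{Removing a pocket}

A \emph{pocket} is a non-straight arc $[a,b]$ with $\int_a^bk=0$ whose endpoints lie on a common supporting line of the curve.
We always use coordinates $(x,y)$ in which $\gamma(a)=0$ and $\theta(a)=0$.
Then $y\geq0$ on the whole curve, and $|\theta|\leq\cN[\gamma]$ on $[a,b]$.
A pocket is \emph{simple} if it splits into three consecutive arcs on which $k\geq0$, $k\leq0$ and $k\geq0$, respectively.

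\begin{proposition}\label{prop:pocket}
There is $\omega_1=\omega_1(\bar\gamma)>0$ with the following property.
If $\gamma\in\K(\bar\gamma)$ is smooth, $\cN[\gamma]\leq\omega_1$, and $[a,b]$ is a simple pocket, then $\gamma$ unfolds to a curve with $k\geq0$ on $[a,b]$.
\end{proposition}

\begin{proof}
Consider any sequence of such curves and pockets with $\cN\to0$.
It suffices to prove the conclusion for the late terms of a subsequence.
We omit the index, and $o(1)$ refers to this limit.
We may assume that $a\to a_*$, $b\to b_*$, and $\gamma\to\gamma_*$ in $C^1$.
The limit is convex, and $\theta_*=0$ on $[a_*,b_*]$.
Fix $r>0$ such that $\gamma_*([a_*,b_*])+re_2$ lies in the open region bounded by $\gamma_*$.

\textbf{Step 1} (\textsl{The arc to be flattened})\textbf{.}
On $[a,b]$ the angle rises from $0$, falls, and rises back to $0$, with $\int_a^b\sin\theta=0$.
Put
\[
h:=\int_a^b\theta_+,\qquad \alpha:=\frac1{4r}\int_a^b\theta^2.
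\]
Then $\int_a^b\theta=o(\alpha)$ and $\alpha=o(h)$, so $\max\theta_\pm>\alpha$.
Let $a_1$ be the first point of $[a,b]$ with $\theta=\alpha$, and $b_1$ the last one with $\theta=-\alpha$.
Unless indicated otherwise, integrals in this proof are over $[a_1,b_1]$.
Since $|\theta|\leq\alpha$ on the discarded ends, where it has fixed signs, a further subsequence satisfies
\begin{equation}\label{eq:data}
\int\theta_\pm=(1+o(1))h,\quad \int\theta^2=(4r+o(1))\alpha,\quad \frac{a_1+b_1}2+\frac1{2\alpha}\int\theta\to s_*
\end{equation}
for some $s_*\in[a_*,b_*]$.
In particular $\int\theta=O(\alpha)$.
Since $y\geq0$, we also have
\begin{equation}\label{eq:support}
\int_s^a\sin(\theta-\alpha)\leq-\frac\alpha3(a-s)\qquad\text{if $s\leq a$ and $|\theta|\leq\tfrac12$ on $[s,a]$,}
\end{equation}
with room to spare, and the mirror inequality holds to the right of $b$.

Apply Lemma \ref{lem:insert} with $Y=\{\pm\alpha\}$, changing $\theta$ by $o(\alpha)$.
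After a rotation by $o(\alpha)$ and a change of $\alpha$ by $o(\alpha)$, we again have $\theta(a_1)=\alpha=-\theta(b_1)$.
The monotonicity pattern, \eqref{eq:data} and \eqref{eq:support} persist, and now $k=0$ near $a_1$ and $b_1$.

Choose a smooth function $F_0$ with $0\leq F_0'\leq1$, $F_0=0$ on $(-\infty,\alpha]$, and $F_0(\vartheta)\geq\vartheta-2\alpha$.
By \eqref{eq:data} there are $\lambda_\pm=1-o(1)$, at most $1$, such that
\[
f:=\lambda_+F_0(\theta)-\lambda_-F_0(-\theta)\qquad\text{satisfies}\qquad\int f=0.
\]
Both $f$ and $\theta-f$ are nondecreasing functions of $\theta$ with the sign of $\theta$.
Moreover $\int(\theta-f)^2=o(\alpha)$.

\textbf{Step 2} (\textsl{Opening the rest of the curve})\textbf{.}
Put $z:=\gamma_*(s_*)+re_2$.
Choose finitely many regular points of $\gamma_*$, with $\theta_*\not\equiv0\pmod{2\pi}$ at each, such that $z$ is interior to the convex hull of their images and the first three images are not collinear.
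Write $z$ as a barycenter of these points with positive weights.
Adding a small constant and passing to narrow bumps, we obtain a rate $\rho_*$ of the form \eqref{eq:rho} such that, on $\gamma_*$,
\[
M[\rho_*k_*]=(1,z)
\]
and the vectors $M[\beta_ik_*]$, $i=1,2,3$, are independent.
Note that $c\leq1/(2\pi)$.
Fix a small $\ve>0$, and fix $u<a_*\leq b_*<v$ with $\theta_*(u)=-\ve$ and $\theta_*(v)=\ve$.
All bumps vanish on $[u,v]$.
Constants in $O(\cdot)$ below are independent of $\ve$.

Let a parameter $q$ decrease from $1$ to $0$, and let a dot denote $-\partial_q$.
Keep $\gamma(a_1)$ fixed and define
\begin{align*}
\theta_q&:=qf+q^2(\theta-f)&&\text{on }[a_1,b_1],\\
\dot k_q&:=-4\alpha q\,\rho k_q&&\text{on }[b_1,a_1+2\pi],
\end{align*}
where $\rho=\rho_*+\sum_{i\leq3}\lambda_i(q)\beta_i$ is to be determined.
Since $k=0$ near $a_1$ and $b_1$, the curvature is smooth.
On the whole curve,
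\begin{equation}\label{eq:split}
-\dot k_q=4\alpha q\,\rho k_q+g'\mathbf 1_{[a_1,b_1]},\qquad g:=(1-4c\alpha q^2)f+q(2-4c\alpha q^2)(\theta-f).
\end{equation}
From now on $\gamma,T,N,Q,M$ refer to the curve at time $q$, while $\theta$ remains the initial angle.
We have $|g|\leq2|\theta|$ and $|\theta_q|\leq q|\theta|$.
Uniformly in $q$,
\begin{equation}\label{eq:g}
\begin{gathered}
g(a_1)=-g(b_1)=(2+o(1))q\alpha,\\
\int g=(2+o(1))q\int\theta,\qquad\int g\theta_q=(4r+o(1))q\alpha.
\end{gathered}
\end{equation}
Integrating by parts and using \eqref{eq:data}, we find
\begin{align*}
-\int g'\,(1,\gamma)&=\Big(2g(a_1),\ g(a_1)\big(\gamma(a_1)+\gamma(b_1)\big)+\int gT\Big)\\
&=4\alpha q\big((1,z)+o(1)\big).
\end{align*}
The left-hand side is smooth in $q$ and vanishes at $q=0$, so it remains smooth after division by $q$.
Therefore $M[\dot k_q]=0$ is a smooth ODE for the three functions $\int_q^14\alpha q'\lambda_i\,dq'$.
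It is solvable on all of $[0,1]$, with $\lambda_i=o(1)$ and $\theta_q\to\theta_*$ uniformly.
We obtain a smooth motion of closed curves satisfying (iii) of Theorem \ref{thm:unfold}, at the end of which $[a_1,b_1]$ is straight.
It remains to show that no distance decreases.

\textbf{Step 3} (\textsl{Pairs on the same arc})\textbf{.}
On the convex curve $\gamma_*$ we have $Q[\rho_*k_*]>0$ for every non-straight arc of length less than $2\pi$.
By continuity and \eqref{eq:tame}, for any fixed $\ve'>0$ and late terms of the sequence,
\begin{equation}\label{eq:Qrho}
Q[\rho k_q]\geq0\qquad\text{on all arcs of length at most $2\pi-\ve'$.}
\end{equation}
We take $\ve':=\frac12\min\{a_*-u,v-b_*\}$.
Pairs in $[a_1,b_1]$ are covered by \eqref{eq:split}, \eqref{eq:Qrho} and \eqref{eq:double}.

A subarc $[s,s']$ of $[b_1,a_1+2\pi]$ is covered by \eqref{eq:Qrho} unless it contains $[v,u+2\pi]$.
In that case $\rho k_q$ has mass $1+O(\ve)$ and barycenter $z+O(\ve)$ on it.
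Also $\gamma(s')-\gamma(s)$ has direction $-e_1+O(\ve)$, and $y(s)=O(\ve)$.
Since $A_{s,s'}$ is affine, $Q[\rho k_q](s,s')=|\gamma(s')-\gamma(s)|(r+O(\ve))>0$.

\textbf{Step 4} (\textsl{Mixed pairs})\textbf{.}
Let $s'\in[a_1,b_1]$ and $s\in[v-2\pi,a_1]$, and put $\hat g:=g-g(a_1)$.
By \eqref{eq:split}, \eqref{eq:Qrho} and integration by parts, it suffices to prove
\begin{equation}\label{eq:goal}
(\gamma(s')-\gamma(s))\cdot W\geq0,\qquad W:=-\int_{a_1}^{s'}\hat gN.
\end{equation}
Write $W=H(s')T(a_1)-G(s')N(a_1)$, so that
\[
H(s')=\int_{a_1}^{s'}\hat g\sin(\theta_q-q^2\alpha),\qquad G(s')=\int_{a_1}^{s'}\hat g\cos(\theta_q-q^2\alpha).
\]
The integrand of $H$ is nonnegative.
Choose $w$ with $\theta\geq0$ on $[a_1,w]$ and $\theta\leq0$ on $[w,b_1]$.

Suppose first that $s'\leq w$.
On the initial interval where $\theta\geq\alpha$, the function $\hat g$ is nonnegative, with total integral at least $h/2$.
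On the rest of $[a_1,w]$ we have $|\hat g|\leq2\alpha=o(h)$.
Hence $\int_{a_1}^{s'}|\hat g|\leq2\int_{a_1}^{s'}\hat g$, and so
\[
G(s')\geq0,\qquad W=-|W|(e_2+o(1)).
\]
For $s\in[v-2\pi,u]$ the height $y(s)$ is bounded away from zero, so \eqref{eq:goal} holds for these $s$ and all $s'\leq w$.

Next let $s\in[u,a_1]$, with $s'\in[a_1,b_1]$ arbitrary.
By \eqref{eq:double} we have $(\gamma(s')-\gamma(a_1))\cdot W\geq0$.
On $[u,a_1]$ we have $\theta_q-q^2\alpha=\lambda(\theta-\alpha)$ for a constant $\lambda\in[1-\alpha,1]$.
Now use \eqref{eq:support}, the inequality $\theta\leq\alpha$ on $[a,a_1]$, and the bound $|\sin\lambda\vartheta-\lambda\sin\vartheta|\leq(1-\lambda)|\vartheta|^3$ for $|\vartheta|\leq1$.
For small $\ve$ they give $\int_s^{a_1}\sin(\theta_q-q^2\alpha)\leq0$.
Thus $\gamma(a_1)-\gamma(s)$ has direction $\cos\phi\,T(a_1)-\sin\phi\,N(a_1)$ with $0\leq\phi\leq2\ve$, and it remains to check that
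\begin{equation}\label{eq:last}
H(s')\cos\phi+G(s')\sin\phi\geq0.
\end{equation}
This is clear if $G(s')\geq0$.
Otherwise $s'>w$, so $\hat g\leq0$ on $[s',b_1]$.
By \eqref{eq:g},
\[
G(b_1)=O(q\alpha),\qquad H(b_1)=(4r+o(1))q\alpha.
\]
Since $G(b_1)\leq G(s')<0$, both $G(s')$ and $\int_{s'}^{b_1}|\hat g|$ are $O(q\alpha)$.
Consequently $H(s')=H(b_1)-o(q\alpha)\geq3rq\alpha$, and \eqref{eq:last} holds for small $\ve$.

The mirror arguments, based at $b_1$, treat $s\in[v,u+2\pi]$ with $s'\geq w$, and $s\in[b_1,v]$ with any $s'\in[a_1,b_1]$.
All pairs are now covered.
\end{proof}

\subsection{Proof of the unfolding theorem}

A \emph{hull point} is a parameter at which the curve meets the boundary of its convex hull.
The closure of each complementary arc of the set of hull points is a pocket.
Indeed, its endpoints span an edge of the hull, and replacing the arc by that edge gives a Jordan curve with the same total curvature.

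\begin{proof}[Proof of Theorem \ref{thm:unfold}]
We may assume that $\gamma_0$ is counterclockwise and non-convex.

\textbf{Step 1} (\textsl{Finitely many sign changes})\textbf{.}
Apply Lemma \ref{lem:insert} to the set $Y$ of critical values of $\theta_0$, which is null by Sard's theorem.
The new curvature is supported in finitely many components of $\{k_0\neq0\}$.
Unless the new curve is convex, $\T$ therefore splits into $n\geq1$ maximal closed arcs on which $k\geq0$ and $k\not\equiv0$, separated by $n$ arcs on which $k\leq0$.
We call them positive and negative arcs.
Unfolding does not increase their number.

Take the new curve as $\bar\gamma$, and fix $0<\omega_2\leq\min\{\omega/2,\omega_1,\pi/n\}$.
By Lemma \ref{lem:leave} with $\mathcal C=\{\cN\geq\omega_2\}$, we unfold further until $\cN<\omega_2$.
This inequality persists under unfolding.
It now suffices to show that such a curve $\gamma$, if non-convex, unfolds to one with fewer negative arcs.

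\textbf{Step 2} (\textsl{Producing a simple pocket})\textbf{.}
Choose a positive arc $I_0$ with $\int_{I_0}k\geq2\pi/n$.
Since $\int k_+=2\pi+\cN$, any further unfolding leaves $\int_{I_0}k>\omega_2$.
A pocket has $\int k_+<\omega_2$, so $I_0$ always contains a hull point.
Let $I$ be the next positive arc, which is $I_0$ itself if there is only one.
We claim that $\gamma$ unfolds, keeping its positive and negative arcs, to a curve for which $I$ also contains a hull point.

Assume that this is not already the case, and take $\gamma$ as the reference curve, keeping $\Lambda$ and $\omega$.
Let $\mathcal C\subset\K(\gamma)$ consist of the curves that retain at least half of the curvature of $\gamma$ a.e.\ on $I$, and for which $I$ lies in a pocket.
This is a compact set of non-convex curves containing $\gamma$.
We show that each of its members has a hinge system disjoint from $I$.

Let $[a,b]\supset I$ be a pocket, and take small regular values $\pm\ve$.
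Let $\tilde a$ be the last point before $a$ with $\theta=-\ve$, and $\tilde b$ the first point after $b$ with $\theta=\ve$.
Then $|\theta|\leq\omega_2$ on $[\tilde a,\tilde b]$, and $0\leq y\leq2\pi\ve$ on $[\tilde a,a]\cup[b,\tilde b]$.
The tangent line at $\tilde a$ lies strictly below the rest of $\gamma([\tilde a,\tilde b])$, because $\theta>-\ve$ on $(\tilde a,a]$ and $y\geq0$.
The same holds at $\tilde b$.

For almost every small $\vartheta$, the function $y\cos\vartheta-x\sin\vartheta$ has a unique maximum point $w$ on $[\tilde a,\tilde b]$, and $\vartheta$ is regular.
If $\ve$ and $\vartheta$ are small, then $w\in(a,b)$, since $y$ is positive somewhere in the pocket.
It is a regular point of negative sign, so $w\notin I$.
Use $\tilde a,w,\tilde b$ as hinges, and cut the remaining arc at a fine set of regular values containing $\pm\ve$.
This is the required hinge system.

By Lemma \ref{lem:leave}, $\gamma$ unfolds to a curve outside $\mathcal C$ that retains more than half of its curvature on $I$.
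So $I$ no longer lies in a pocket, which proves the claim.

\textbf{Step 3} (\textsl{Conclusion})\textbf{.}
The interior of the negative arc between $I_0$ and $I$ contains no hull point, since near it the curve passes strictly to the right of each of its tangent lines.
Hence this arc lies in a pocket with one endpoint in $I_0$ and the other in $I$.
Such a pocket is simple, and Proposition \ref{prop:pocket} removes the negative arc.
After at most $n$ repetitions of Steps 2 and 3 we reach a smooth Jordan curve with $k\geq0$, which is convex.
\end{proof}

\end{document}
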